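# Sharp Quantum Query Bounds for the Value of Zero-Sum Games with Truncated Reweighting

Claude

*Autonomous unpublished manuscript*

## Abstract

The value of an $m\times n$ zero-sum game with bounded payoffs can be estimated to within $\varepsilon$ from a number of quantum queries proportional to $\sqrt{m+n}$, but the optimal dependence on $\varepsilon$ has remained open. We show that $\Omega(\sqrt{(m+n)\log(1/\varepsilon)}\,\varepsilon^{-2})$ queries are necessary whenever $\min\{m,n\}\ge\varepsilon^{-12}$, even if no strategy is requested and the output is a single bit. The proof represents the behavior of an algorithm on many biased input distributions by reweighting one reference run on uniform input. Truncating that run at low degree along the direction of the bias controls the likelihood ratio, and matrix concentration makes the control uniform over algorithms. A planted logistic model then converts many undetectable biases into a change in the value of a game. A multiscale sampling procedure attains the lower bound up to logarithmic factors, so the query complexity of the value is $\widetilde\Theta(\sqrt{m+n}\,\varepsilon^{-2})$ in this range. As an application, approximating the optimal value of a linear or semidefinite program requires quadratic dependence on the scale-invariant precision parameter.

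## 1 Introduction

Matrix games provide a normal form for linear programming, and their values include quantities such as the best classification margin attainable from a set of base classifiers. Given a payoff matrix $A\in[-1,1]^{m\times n}$, the value is

$$
\operatorname{val}(A)=\max_{x\in\Delta_n}\min_{i}(Ax)_i=\min_{y\in\Delta_m}\max_{c}(A^\top y)_c ,
$$

where $\Delta_n$ is the probability simplex. Classical sampling estimates it to within $\varepsilon$ from $\widetilde O((m+n)\varepsilon^{-2})$ entries (Grigoriadis and Khachiyan, 1995). Quantum search reduces the dimension factor to its square root (Li et al., 2019; van Apeldoorn and Gilyén, 2019b), and the best published query bound of this form is $\widetilde O(\sqrt{m+n}\,\varepsilon^{-5/2})$ (Bouland et al., 2023; see also Gao et al., 2023). Sannia et al. (2026) obtain $\widetilde O((m+n)\varepsilon^{-4/3})$, which is better for smaller games, and note that the optimal joint dependence on size and accuracy is open. Because quantum computers estimate a single mean with $O(1/\varepsilon)$ queries, one might expect the value to be cheaper still.

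Lower bounds have not excluded this possibility. Li et al. (2019) prove an $\Omega(\sqrt{m+n})$ bound at constant accuracy. Sannia et al. (2026) prove an $\Omega(\sqrt{(m+n)/\varepsilon})$ bound for returning strategies in large games, and Senge (2026, Section 10.31.2) reports a precision-dependent bound based on the relational adversary method. Hiding one slightly shifted row gives order $\sqrt{m+n}/\varepsilon$, and we know of no earlier bound for the value with a higher power of $1/\varepsilon$ multiplying $\sqrt{m+n}$. For optimal values of linear programs, van Apeldoorn et al. (2020) prove a lower bound in terms of the dimensions. Van Apeldoorn and Gilyén (2019a) prove bounds linear in the precision parameter for other input models, and ask what dependence on this parameter can be established for entry queries.

We determine the precision exponent for large games: it equals two. The main contribution is the lower bound, which holds for deciding on which side of a known gap the value lies. This differs in kind from a bound for computing strategies. A strategy can reveal the locations of $\varepsilon^{-2}$ hidden rows, whereas a decision reveals one bit. Moreover, if an optimal strategy spreads its mass over that many rows, replacing one of them changes the value by much less than $\varepsilon$.

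Our approach is based on *truncated reweighting*. We first show that $o(K)$ quantum queries cannot distinguish a uniform string of $K$ bits from one with bias $O(\sqrt{\log M/K})$ toward an unknown member of a known random dictionary of $M$ strings, where $M$ is a sufficiently large power of $K$. All $M$ alternatives are analyzed by reweighting the same reference run. We then superimpose many such biases until they create a large margin, and hide each of the $K$ bits behind a search and a counting problem.

Several ingredients have precedents. The final composition with search and counting follows van Apeldoorn et al. (2020), with a different outer function and a different embedding. The comparison of runs is a hybrid argument in the sense of Bennett et al. (1997). Related limits on quantum mean estimation concern returning a whole vector of means (van Apeldoorn, 2021; Cornelissen et al., 2022) or oracles without inverses (Tang and Wright, 2025). Our bound concerns a decision and allows inverse queries. The choice of dictionary matters, since a bias $\theta$ toward a Hadamard codeword is found with $O(1/\theta)$ queries (Adcock and Cleve, 2002).

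Section 2 fixes the model, Section 3 gives the constructions, and Section 4 states their properties. Section 5 treats linear and semidefinite programs, and Section 6 concludes.

## 2 Game Value Estimation

Let $\mathsf Q(m,n,\varepsilon)$ be the least number of quantum queries to the entries of $A$ that suffice to estimate $\operatorname{val}(A)$ to within $\varepsilon$ with probability at least $2/3$, for every $A\in[-1,1]^{m\times n}$. Controlled and inverse queries are allowed, and all other operations are free. For a partial Boolean function $f$, write $\mathsf Q(f)$ for its bounded-error quantum query complexity. Logarithms are natural, and $\widetilde O$ and $\widetilde\Theta$ suppress powers of $\log((m+n)/\varepsilon)$.

A $q$-query algorithm on $b\in\{\pm1\}^K$ has a finite-dimensional state space and unit state vectors

$$
\psi_{t+1}(b)=U_{t+1}O(b)\psi_t(b),\qquad O(b)=\sum_{k=0}^{K}b_k\Gamma_k,\qquad t=0,\ldots,q-1. \tag{1}
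$$

Here $b_0=1$, the $\Gamma_k$ are orthogonal projectors summing to the identity, and neither $\psi_0$ nor the unitaries $U_t$ depend on $b$. The acceptance probability is $p(b)=\|\Gamma_{\rm acc}\psi_q(b)\|^2$ for a projector $\Gamma_{\rm acc}$. We identify functions on the cube with multilinear polynomials. The coordinates of $\psi_t$ then have degree at most $t$ (Beals et al., 2001).

For $\mu\in[-1,1]^K$, let $P_\mu$ be the product distribution on $\{\pm1\}^K$ with mean $\mu$, and let $\mathbb E_\mu$ and $\|\cdot\|_\mu$ denote its expectation and $L^2$ norm. Thus $P_0$ is uniform. Operators on scalar functions act coordinatewise on vector-valued functions.

## 3 Proposed Construction

### 3.1 Reweighting

Let $W\in\{\pm1\}^{K\times M}$ have independent uniform entries and columns $W_1,\ldots,W_M$. Once drawn, this dictionary is fixed and known to the algorithm. For $\theta\in[0,1]$, we compare $P_0$ with the mixture $M^{-1}\sum_cP_{\theta W_c}$. The likelihood ratio of $P_\mu$ to $P_0$ is

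$$
L_\mu(b)=\prod_{k=1}^K(1+\mu_kb_k),
$$

so that, with $\Phi=\Gamma_{\rm acc}\psi_q$,

$$
\mathbb E_{\theta w}\,p=\langle\Phi,L_{\theta w}\Phi\rangle_0\qquad\text{for every }w\in\{\pm1\}^K. \tag{2}
$$

The reference state $\Phi$ is the same for all $w$. However, $\mathbb E_0L_{\theta w}^2=(1+\theta^2)^K$, and we need $K\theta^2$ to be a large multiple of $\log M$. In that regime the two distributions are statistically distinguishable, so the weights must be controlled by using the bound on the number of queries.

### 3.2 Truncation

For $w\in\{\pm1\}^K$ and an integer $j\ge0$, define

$$
D_w=\sum_{k=1}^Kw_k\partial_k,\qquad \mathcal F_{w,j}=\ker D_w^{\,j+1}.
$$

Thus $\mathcal F_{w,j}$ consists of the multilinear polynomials that have degree at most $j$ along every line parallel to $w$. Their total degree may be much larger. Let $\Pi_w$ be the orthogonal projector onto $\mathcal F_{w,j}$ in $L^2(P_0)$. We replace the multiplication operator in (2) by

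$$
G_w=\Pi_wL_{\theta w}\Pi_w .
$$

For $j$ a small multiple of $\log M$, the norm of $G_w$ is only a small power of $M$. At the same time, an algorithm making few queries remains close to $\mathcal F_{w,j}$ for most columns $w$ of the dictionary.

### 3.3 Planted margins

A single bias is too weak to change the value of our game, so we combine many. For small $\varepsilon$, set

$$
\begin{gathered}
\gamma=9\varepsilon,\qquad M=\lceil\gamma^{-11}\rceil,\qquad K=\lceil64\gamma^{-2}\log M\rceil,\qquad \eta=10^{-7},\qquad\Lambda=\eta^{-3},\\
s=\lfloor\eta^2\gamma^{-2}\rfloor,\qquad\beta=(\gamma s)^{-1},\qquad\theta=\tanh(2\beta).
\end{gathered}\tag{3}
$$

Draw $c_1,\ldots,c_s$ independently and uniformly from $[M]$, and put $S_k=\sum_{i=1}^sW_{kc_i}$. Given these indices, generate independent signs $b_k$ with means $\tanh(\beta S_k)$. Let $\nu_W$ denote the resulting law of $b$.

Let $W'$ be an independent copy of $W$, and write $V=[W,W']$. Define the partial function $f_V$ on $\{\pm1\}^K$ by

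$$
f_V(b)=
\begin{cases}
1,&\text{if some }x\in\Delta_{2M}\text{ satisfies }\gamma\le b_k(Vx)_k\le\Lambda\gamma\text{ for all }k,\\[2pt]
0,&\text{if }\max_cK^{-1}\sum_kb_kV_{kc}\le\gamma/4 .
\end{cases}
$$

Averaging over $k$ shows that the two cases are disjoint. The planted columns give most coordinates a suitable margin, and the columns of $W'$ will be reweighted to correct the others.

### 3.4 Embedding in a game

Suppose $m\ge n\ge\varepsilon^{-12}$. Let $B=\lfloor m/(2K)\rfloor$, and let $R$ be the largest even integer not exceeding $2/((\Lambda+1)\gamma)$. The input consists of strings

$$
X_{k,\sigma,i}\in\{\pm1\}^{\mathbb Z_R},\qquad k\in[K],\quad\sigma\in\{\pm1\},\quad i\in[B].
$$

Each string has sum $0$, in which case it is *marked*, or sum $2$. For each $k$, exactly one string is marked, and $b_k$ denotes its label $\sigma$. Draw independent uniform shifts $\tau_k\in\mathbb Z_R$, and define

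$$
A_{(k,\sigma,i),(c,a)}=\tfrac12\{\sigma V_{kc}+X_{k,\sigma,i}(a+\tau_k)\},\qquad c\in[2M],\quad a\in\mathbb Z_R. \tag{4}
$$

This matrix has $2KB\le m$ rows and $2MR\le\varepsilon^{-12}$ columns. Duplicating rows and columns extends it to size $m\times n$ without changing its value.

### 3.5 Matching procedure

For the upper bound, let $A$ be arbitrary and $N=m+n$. A candidate is a triple $z=(x,y,v)\in\Delta_n\times\Delta_m\times[-1,1]$. Its violations are

$$
e_i(z)=v-(Ax)_i\quad\text{for a row }i,\qquad e_i(z)=(A^\top y)_i-v\quad\text{for a column }i .
$$

If all $N$ violations are at most $\varepsilon$, then $|v-\operatorname{val}(A)|\le\varepsilon$. Set

$$
\lambda=\lceil\log(2N/\varepsilon)\rceil,\qquad\rho=8\lambda,\qquad T=\rho^2/2,\qquad\varepsilon_h=\varepsilon\rho^h,\qquad k_h=\lceil C\rho\lambda^2\varepsilon_h^{-2}\rceil,
$$

where $C$ is a large absolute constant. Let $H$ be the first level with $\varepsilon_H\ge2$.

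> **Algorithm 1.** Multiscale sampling, $\mathrm{Solve}(h,I)$
>
> The set $I$ contains at least one row and one column, and the submatrix indexed by $I$ has been read. If $h=H$, return an exact equilibrium of this subgame together with its value. Otherwise, for $t=1,\ldots,T$:
>
> 1. Define $\omega_{t,i}=\exp\{\sum_{t'<t}e_i(z_{t'})/\varepsilon_{h+1}\}$ and $Z_t=N\exp\{3(t-1)/(4\rho)\}$. Draw independent uniform $u_i\in(0,1)$ for all rows and columns.
> 2. Use quantum search to find a set $I_t$ such that
> $$\{i:u_i\le k_h\omega_{t,i}/Z_t\}\subseteq I_t\subseteq\{i:u_i\le2k_h\omega_{t,i}/Z_t\}.$$
> 3. Read the new entries indexed by $I\cup I_t$, and set $z_t=\mathrm{Solve}(h+1,I\cup I_t)$.
>
> Return $T^{-1}\sum_tz_t$. The initial call has $h=0$, with $I$ consisting of one row and one column.

The procedure combines the retention of sampled constraints (Clarkson, 1995), multiplicative weights (Freund and Schapire, 1999), and quantum sampling in batches (Hamoudi, 2022; Bouland et al., 2023). The recursion draws large, accurate samples rarely and reuses each of them throughout all coarser subproblems.

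## 4 Theoretical Properties

We first bound the advantage in detecting one hidden bias, and then transfer this bound to the value of a game. Section A of the Supplementary Material contains all proofs.

### 4.1 Indistinguishability of a hidden bias

**Lemma 1** (Low degree along a direction). *Let $w\in\{\pm1\}^K$, $\theta\in[0,1]$, and $j\ge0$.*

1. *Multiplication by any $b_k$ maps $\mathcal F_{w,j}$ into $\mathcal F_{w,j+2}$.*
2. *Every $f\in\mathcal F_{w,j}$ satisfies $\|f\|_{\theta w}\le\exp(\theta\sqrt{jK})\,\|f\|_0$.*
3. *The projector $\Pi_w$ preserves each space of homogeneous polynomials. If $w$ is uniform and $q\le K/2$, then on polynomials of degree at most $q$,*
$$
\mathbb E_w(I-\Pi_w)\preceq\left(\frac q{K-q}\right)^{j+1}I .
$$

**Proposition 1** (Uniform bound on the advantage). *Let $K\ge11$, $\theta\in[0,1]$, and let the integers $j\ge0$ and $1\le q\le K/2$ satisfy $\{q/(K-q)\}^{j+1}\le1/M$. With probability at least $1-3\cdot2^{-K}$ over $W$, every algorithm making at most $q$ queries satisfies*

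$$
\left|\frac1M\sum_{c=1}^M\mathbb E_{\theta W_c}\,p-\mathbb E_0\,p\right|\le10\,\Xi^2\,\frac{K^{3/2}}{\sqrt M},\qquad\Xi=\exp\{\theta\sqrt{(j+2)K}\}. \tag{5}
$$

The event in Proposition 1 does not depend on the algorithm. The bound therefore applies to algorithms designed for the realized dictionary.

### 4.2 Lower bound for the value

In this subsection the parameters are those of (3), and $\varepsilon$ is below a sufficiently small absolute constant.

**Lemma 2** (Margins under the planted law). *With probability at least $0.95$ over $V$, a draw $b\sim\nu_W$ satisfies $f_V(b)=1$ with probability at least $0.9$. For every $V$, a draw $b\sim P_0$ satisfies $f_V(b)=0$ with probability at least $1-2/M$.*

**Lemma 3** (Reduction to one bias). *Fix $W$, and suppose the left side of (5) is at most $\delta$ for every algorithm making at most $2q$ queries. Then every $q$-query algorithm satisfies $|\mathbb E_{\nu_W}p-\mathbb E_0p|\le s\delta$.*

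**Proposition 2** (Linear complexity of the margin problem). *There is an absolute constant $c_*>0$ such that $\mathsf Q(f_V)\ge c_*K$ for some $V$.*

**Theorem 1** (Quadratic lower bound for the value). *There are absolute constants $c_{**},\varepsilon_*>0$ such that, whenever $\varepsilon\le\varepsilon_*$ and $\min\{m,n\}\ge\varepsilon^{-12}$,*

$$
\mathsf Q(m,n,\varepsilon)\ge c_{**}\,\frac{\sqrt{(m+n)\log(1/\varepsilon)}}{\varepsilon^2}.
$$

*The bound holds for entries in $\{-1,0,1\}$ and for deciding whether the value is above or below a known interval of length $2\varepsilon$.*

### 4.3 Sharpness of the exponent

**Proposition 3** (Cost of multiscale sampling). *For all $m,n$ and $\varepsilon\le1/2$, Algorithm 1 can be implemented with $\widetilde O(\sqrt{m+n}\,\varepsilon^{-2}+\varepsilon^{-4})$ queries so that, with probability at least $2/3$, all violations of its output are at most $\varepsilon$.*

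**Corollary 1** (Query complexity of the value). *Under the conditions of Theorem 1,*

$$
\mathsf Q(m,n,\varepsilon)=\widetilde\Theta\!\left(\sqrt{m+n}\,\varepsilon^{-2}\right).
$$

*Moreover, no algorithm estimates the value of every game with $\widetilde O(\sqrt{m+n}\,\varepsilon^{-\alpha}+\varepsilon^{-\alpha'})$ queries for constants $\alpha<2$ and $\alpha'<\infty$.*

Thus, for large games, a one-bit question about the value costs as much as finding near-optimal strategies, up to logarithmic factors.

## 5 Application

The cost of quantum solvers for linear and semidefinite programs is usually expressed through $R_0r_0/\varepsilon$, where $R_0$ and $r_0$ bound the sizes of optimal primal and dual solutions. Theorem 1 gives a lower bound in this parameter for entry queries.

**Corollary 2** (Optimal values of normalized programs). *Under the conditions of Theorem 1, consider linear programs with $n+1$ nonnegative variables, $m+1$ inequality constraints, coefficients in $[-1,1]$, and optimal primal and dual solutions of $\ell_1$ norm at most $2$. Approximating the optimal value to within $\varepsilon/2$ requires $\Omega(\sqrt{(m+n)\log(1/\varepsilon)}\,\varepsilon^{-2})$ queries. The same holds for semidefinite programs with diagonal input matrices.*

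A solver whose leading term is proportional to $\sqrt{m+n}$ therefore needs a factor $(R_0r_0/\varepsilon)^2$ in that term, even when it returns only the objective value. This answers the part of the question of van Apeldoorn and Gilyén (2019a) that concerns precision. We do not address the dependence on the sparsity of semidefinite programs.

## 6 Conclusion

We determined the quantum query complexity of the value of a large zero-sum game up to logarithmic factors. Quantum queries give a quadratic saving in the dimension, but an algorithm attaining that saving must retain the classical factor $\varepsilon^{-2}$. The lower bound follows from reweighting one reference run after truncation along the direction of a hidden bias.

The threshold $\varepsilon^{-12}$ is not optimized, and the constants in Theorem 1 are very small. Proposition 3 bounds queries and makes no claim about gate complexity. Whether estimating the value is easier than finding strategies in smaller games remains open.

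# Supplementary Material

## A Proofs for Sections 4 and 5

### A.1 Preliminary results

We use the following published results.

**Matrix concentration** (Tropp, 2012, Theorems 1.1 and 1.3). Let $Y_1,\ldots,Y_M$ be independent Hermitian matrices of dimension at most $d$. If $0\preceq Y_c\preceq I$ and $\sum_c\mathbb EY_c\preceq I$, then

$$
\Pr\Big\{\Big\|\sum_cY_c\Big\|\ge t\Big\}\le d\,(e/t)^t,\qquad t\ge1. \tag{A.1}
$$

If instead $\mathbb EY_c=0$ and $\|Y_c\|\le a$, then

$$
\Pr\Big\{\Big\|\frac1M\sum_cY_c\Big\|\ge t\Big\}\le2d\exp\{-Mt^2/(8a^2)\}. \tag{A.2}
$$

**Composition** (Høyer et al., 2007; Lee et al., 2011; Kimmel, 2013). For partial Boolean functions $f$ and $g$, applying $f$ to copies of $g$ on disjoint inputs gives $\mathsf Q(f\circ g)=\Omega(\mathsf Q(f)\mathsf Q(g))$.

**Search and counting** (from the adversary bound of Ambainis, 2002). Given $2B$ bits of which exactly one is marked, deciding which half contains it requires $\Omega(\sqrt B)$ queries. For even $R$, deciding whether $R$ signs sum to $0$ or to $2$ requires $\Omega(R)$ queries.

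**Amplitude estimation and amplification** (Brassard et al., 2002). For a known distribution $x$, the quantity $(Ax)_i$ can be estimated to within $a$ with failure probability $\delta$ using $O(a^{-1}\log(1/\delta))$ queries, coherently in $i$. If a circuit accepts with probability at least $a$, then $O(a^{-1/2}\log(1/\delta))$ uses of it produce an accepting outcome with probability at least $1-\delta$. Whatever the acceptance probability, this procedure multiplies the probability of each accepting outcome by at most $O(a^{-1}\log(1/\delta))$.

### A.2 Proof of Lemma 1

Write $\chi_S=\prod_{k\in S}b_k$. The substitution $b_k\mapsto w_kb_k$ is an isometry of $L^2(P_0)$ that carries $D_w$ to $D=\sum_k\partial_k$ and $P_{\theta w}$ to $P_{\theta\mathbf 1}$. For the first two parts we may therefore take $w=\mathbf 1$, and we write $\mathcal F_j=\mathcal F_{\mathbf 1,j}$.

Let $f\in\mathcal F_j$. Since $\partial_k$ commutes with $D$, we have $\partial_kf\in\mathcal F_j$. As polynomials on $\mathbb R^K$, multiplication by $b_k$ raises the degree along any line by at most one. Hence $f_0=f-b_k\partial_kf$ belongs to $\mathcal F_{j+1}$. This polynomial does not involve $b_k$, so $b_kf_0$ is multilinear and belongs to $\mathcal F_{j+2}$. On the cube,

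$$
b_kf=\partial_kf+b_kf_0,
$$

which proves the first part.

For the second part, we use the standard commutation relation for the down and up operators of the Boolean lattice (Proctor, 1982). From $D\chi_S=\sum_{k\in S}\chi_{S\setminus\{k\}}$ and $D^*\chi_S=\sum_{k\notin S}\chi_{S\cup\{k\}}$, we obtain

$$
(DD^*-D^*D)\chi_S=(K-2|S|)\chi_S .
$$

We claim that

$$
\|Df\|_0^2\le jK\|f\|_0^2,\qquad f\in\mathcal F_j. \tag{A.3}
$$

This is immediate for $j=0$. For $j\ge1$, put $g=Df\in\mathcal F_{j-1}$. By induction,

$$
\|D^*g\|_0^2\le\|Dg\|_0^2+K\|g\|_0^2\le jK\|g\|_0^2 .
$$

Thus $\|g\|_0^2=\langle f,D^*g\rangle_0\le\sqrt{jK}\,\|f\|_0\|g\|_0$, which gives (A.3).

Let $\widetilde f(b)=f(b+\theta\mathbf 1)=\sum_{i\le j}\theta^iD^if(b)/i!$. Iterating (A.3) yields $\|\widetilde f\|_0\le\exp(\theta\sqrt{jK})\|f\|_0$. Under $P_{\theta\mathbf 1}$, the products $\prod_{k\in S}(b_k-\theta)$ are orthogonal, with squared norms $(1-\theta^2)^{|S|}\le1$. Since $f(b)=\widetilde f(b-\theta\mathbf 1)$, it follows that $\|f\|_{\theta\mathbf 1}\le\|\widetilde f\|_0$.

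For the third part, $D_w$ lowers homogeneous degree by one. Its powers therefore have graded kernels, and $\Pi_w$ preserves each homogeneous space. In the basis $\{\chi_S\}$,

$$
(\Pi_w)_{S,S'}=\chi_S(w)\chi_{S'}(w)(\Pi_{\mathbf 1})_{S,S'},
$$

so averaging over $w$ removes the off-diagonal entries. By permutation symmetry, the diagonal entries depend only on $d=|S|$.

On degree $d$, the rank of $I-\Pi_{\mathbf 1}$ equals that of $D^{j+1}$. This rank is zero for $d\le j$ and at most $\binom K{d-j-1}$ otherwise. For $j<d\le q$, each diagonal entry of $I-\Pi_{\mathbf 1}$ is consequently at most

$$
\binom K{d-j-1}\Big/\binom Kd=\prod_{i=0}^j\frac{d-i}{K-d+1+i}\le\left(\frac q{K-q}\right)^{j+1}.\qquad\square
$$

### A.3 Proof of Proposition 1

We first specify the event on $W$. Lemma 1 gives $0\preceq G_w\preceq\Xi^2I$, because $\langle f,G_wf\rangle_0=\|\Pi_wf\|_{\theta w}^2$. Let $\overline G=\mathbb E_wG_w$, where $w$ is uniform. All operators act on spaces of dimension at most $2^K$. By the third part of Lemma 1, (A.1), and (A.2),

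$$
\sum_{c=1}^M(I-\Pi_{W_c})\preceq KI\quad\text{on polynomials of degree at most }q, \tag{A.4}
$$

and

$$
\Big\|\frac1M\sum_{c=1}^MG_{W_c}-\overline G\Big\|\le4\,\Xi^2\sqrt{K/M}, \tag{A.5}
$$

except with probability at most $2^K(e/K)^K+2\cdot2^Ke^{-2K}\le3\cdot2^{-K}$. Fix $W$ satisfying both inequalities, and fix an algorithm, padded to make exactly $q$ queries.

We next bound the effect of truncation under the biased law. For a fixed $w$, put $r_t=(I-\Pi_w)\psi_t$, so that $r_0=0$. Let $\mathcal U_t$ denote pointwise multiplication by the unitary $U_{t+1}O(b)$. This map is an isometry for every norm $\|\cdot\|_\mu$. Define

$$
\xi_t=r_{t+1}-\mathcal U_tr_t=\mathcal U_t\Pi_w\psi_t-\Pi_w\psi_{t+1}.
$$

The first expression shows that $\|\xi_t\|_0\le\|r_t\|_0+\|r_{t+1}\|_0$. The second, together with (1) and the first part of Lemma 1, shows that the coordinates of $\xi_t$ lie in $\mathcal F_{w,j+2}$. The second part of Lemma 1 therefore gives

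$$
\|r_{t+1}\|_{\theta w}\le\|r_t\|_{\theta w}+\|\xi_t\|_{\theta w}\le\|r_t\|_{\theta w}+\Xi\,(\|r_t\|_0+\|r_{t+1}\|_0).
$$

Summing over $t$,

$$
\delta_w:=\|r_q\|_{\theta w}\le2\,\Xi\sum_{t=1}^q\|(I-\Pi_w)\psi_t\|_0. \tag{A.6}
$$

The projectors $\Gamma_{\rm acc}$ and $\Pi_w$ act on different tensor factors and commute. Hence $\|\Phi-\Pi_w\Phi\|_{\theta w}\le\delta_w$. Since $\|\Phi\|_{\theta w}\le1$, (2) yields

$$
|\mathbb E_{\theta w}\,p-\langle\Phi,G_w\Phi\rangle_0|\le2\delta_w+\delta_w^2. \tag{A.7}
$$

Each $\psi_t$ has norm one and degree at most $q$. By (A.4), (A.6), and Minkowski's inequality,

$$
\Big(\frac1M\sum_c\delta_{W_c}^2\Big)^{1/2}\le2\,\Xi\,q\sqrt{K/M}\le\Delta,\qquad\Delta:=\Xi K^{3/2}M^{-1/2}.
$$

The third part of Lemma 1 gives $(\mathbb E_w\delta_w^2)^{1/2}\le\Delta$ in the same way. If $\Delta>1$, then (5) is trivial. Otherwise, averaging (A.7) over the dictionary and over a uniform $w$ gives

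$$
\Big|\frac1M\sum_c\mathbb E_{\theta W_c}\,p-\frac1M\sum_c\langle\Phi,G_{W_c}\Phi\rangle_0\Big|\le3\Delta,
\qquad
|\mathbb E_0\,p-\langle\Phi,\overline G\Phi\rangle_0|\le3\Delta .
$$

The second inequality uses $\mathbb E_wP_{\theta w}=P_0$. Combining these bounds with (A.5) and $\|\Phi\|_0\le1$ proves (5). $\square$

### A.4 Proof of Lemma 2

Throughout, $o(1)$ refers to $\varepsilon\to0$. From (3), for small $\varepsilon$,

$$
64\log M\le K\gamma^2\le65\log M,\qquad\frac{\eta^2}{2\gamma^2}\le s\le\frac{\eta^2}{\gamma^2},\qquad\gamma s\ge1. \tag{A.8}
$$

For uniform $b$, Hoeffding's inequality gives

$$
\Pr\Big\{K^{-1}\sum_kb_kV_{kc}>\gamma/4\Big\}\le e^{-K\gamma^2/32}\le M^{-2}. \tag{A.9}
$$

A union bound over the $2M$ columns proves the second assertion.

For the first assertion, consider the joint law of $V$, the planted indices, and $b$. The indices are distinct except with probability $s^2/M=o(1)$. Condition on distinct indices. Each $S_k$ is then a sum of $s$ independent uniform signs, so $\Pr\{|S_k|=t\}\le2/\sqrt s$ for every $t$. Given $S_k$, the sign of $b_k$ opposes that of $S_k$ with probability at most $e^{-2\beta|S_k|}$.

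Let $Y_k=b_kS_k/s$, let $\overline Y_k$ be the nearest point to $Y_k$ in $[3\gamma,\Lambda\gamma]$, and define the correction

$$
\mu_k=b_k(\overline Y_k-Y_k).
$$

There are at most $4\gamma s$ integers in $[0,3\gamma s]$. Separating nonnegative and negative values of $Y_k$, and using $1/s=\gamma\beta$, gives

$$
\mathbb E(3\gamma-Y_k)_+^2\le\frac{2\gamma^2}{\sqrt s}\Big\{36\gamma s+\sum_{t\ge1}(3+\beta t)^2e^{-2\beta t}\Big\}\le85\gamma^3\sqrt s\le85\eta\gamma^2 .
$$

Here the summand is decreasing, so the sum is at most $\beta^{-1}\int_0^\infty(3+u)^2e^{-2u}\,du=25\gamma s/4$. In addition,

$$
\mathbb E(Y_k-\Lambda\gamma)_+^2\le\frac{\mathbb EY_k^4}{\Lambda^2\gamma^2}\le\frac3{s^2\Lambda^2\gamma^2}\le12\eta^2\gamma^2 .
$$

Thus $\mathbb E\|\mu\|_2^2\le100\eta K\gamma^2\le6500\eta\log M$. By Markov's inequality, $\|\mu\|_2^2\le\frac12\log M$ except with probability $0.0013$. Also, $|S_k|\le s/2$ for all $k$ except with probability $2Ke^{-s/8}=o(1)$, and in that case $\|\mu\|_\infty\le1$.

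It remains to approximate $\mu$ by a convex combination of the columns of $W'$. Inclusions of this kind are known for random polytopes (Litvak et al., 2005); here a direct reweighting suffices. Condition on a vector $\mu$ satisfying the two norm bounds, and recall that $W'$ is independent of $\mu$. The weights $\omega_c=L_\mu(W'_c)$ are independent and nonnegative, and

$$
\mathbb E\omega_c=1,\qquad\mathbb E\,\omega_c(W'_{kc}-\mu_k)=0,\qquad\mathbb E\omega_c^2=\prod_k(1+\mu_k^2)\le\sqrt M .
$$

By Chebyshev's inequality,

$$
\frac1M\sum_c\omega_c\ge\frac12,\qquad\max_k\Big|\frac1M\sum_c\omega_c(W'_{kc}-\mu_k)\Big|\le\frac\gamma2,
$$

except with probability $(4+16K\gamma^{-2})/\sqrt M=o(1)$. The normalized weights $x'\in\Delta_M$ then satisfy $\|W'x'-\mu\|_\infty\le\gamma$.

Let $x$ place half its mass uniformly on the planted columns and half according to $x'$. For every $k$,

$$
b_k(Vx)_k=\tfrac12\{\overline Y_k+b_k(W'x'-\mu)_k\}\in[\gamma,\Lambda\gamma].
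$$

Hence $f_V(b)=1$ except with joint probability $0.0013+o(1)\le0.005$. Markov's inequality over $V$ completes the proof. $\square$

### A.5 Proof of Lemma 3

Let $\zeta_{ki}$ be independent uniform signs. For $0\le i\le s$, let $\nu_i$ be the law obtained by generating conditionally independent $b_k$ with means

$$
\tanh\Big\{\beta\sum_{t\le i}W_{kc_t}+\beta\sum_{t>i}\zeta_{kt}\Big\}.
$$

Then $\nu_s=\nu_W$. Under $\nu_0$ the coordinates are independent and symmetric, so $\nu_0=P_0$.

To compare $\nu_{i-1}$ with $\nu_i$, condition on the common terms

$$
\alpha_k=\beta\sum_{t<i}W_{kc_t}+\beta\sum_{t>i}\zeta_{kt}.
$$

We write the remaining step as a post-processing of randomized response, as in Kairouz et al. (2015). Given $u\in\{\pm1\}^K$, generate independent signs $b_k$ with means

$$
\frac{\sinh2\alpha_k+u_k\cosh2\beta}{\cosh2\alpha_k+\cosh2\beta}\in[-1,1].
$$

If $u\sim P_{\theta w}$, then the $b_k$ are independent. Because $\theta\cosh2\beta=\sinh2\beta$, their means are

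$$
\frac{\sinh2\alpha_k+w_k\sinh2\beta}{\cosh2\alpha_k+\cosh2\beta}=\tanh(\alpha_k+\beta w_k).
$$

Consequently, $u\sim M^{-1}\sum_cP_{\theta W_c}$ produces the conditional version of $\nu_i$, whereas $u\sim P_0=\mathbb E_wP_{\theta w}$ produces that of $\nu_{i-1}$.

Once the randomness of this transformation is fixed, each $b_k$ is a known function of $u_k$. A query to $b$ can then be simulated with at most two queries to $u$. Applying the hypothesis and averaging over the fixed quantities gives $|\mathbb E_{\nu_i}p-\mathbb E_{\nu_{i-1}}p|\le\delta$. Summing over $i$ proves the lemma. $\square$

### A.6 Proof of Proposition 2

By (A.8),

$$
K\theta^2\le4K\beta^2\le C_0\log M,\qquad C_0=1040\,\eta^{-4}.
$$

Set

$$
\kappa=(6400C_0)^{-1},\qquad j=\lfloor\kappa\log M\rfloor-2,\qquad q=\lfloor\tfrac12e^{-2/\kappa}K\rfloor .
$$

For small $\varepsilon$, we have $j+1\ge\frac\kappa2\log M$ and $q/(K-q)\le e^{-2/\kappa}$. The hypothesis of Proposition 1 therefore holds, and

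$$
\Xi^2\le\exp\{2\sqrt{C_0\kappa}\log M\}=M^{1/40}.
$$

Fix $V$ satisfying the conclusions of both Proposition 1 and Lemma 2. By Lemma 3, every algorithm making at most $q/2$ queries satisfies

$$
|\mathbb E_{\nu_W}p-\mathbb E_0p|\le10\,sK^{3/2}M^{-19/40}=O\big(\gamma^{9/40}\log^{3/2}(1/\gamma)\big)=o(1).
$$

An algorithm computing $f_V$ with error at most $1/3$ has $\mathbb E_{\nu_W}p\ge0.6$ and $\mathbb E_0p\le1/3+2/M$. It must therefore make more than $q/2=\Omega(K)$ queries. $\square$

### A.7 Proof of Theorem 1

Since $\operatorname{val}(-A^\top)=-\operatorname{val}(A)$, we may assume $m\ge n$. Fix $V$ as in Proposition 2, and consider the game (4).

Suppose $f_V(b)=1$, with witness $x$. Let the column player choose $c$ according to $x$ and, independently, $a$ uniformly. A marked row pays $b_k(Vx)_k/2\ge\gamma/2$. An unmarked row pays

$$
\tfrac12\{\sigma(Vx)_k+2/R\}\ge\tfrac12\{-\Lambda\gamma+(\Lambda+1)\gamma\}=\gamma/2 .
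$$

Thus $\operatorname{val}(A)\ge\gamma/2$ for every choice of shifts.

Suppose $f_V(b)=0$. Let $X_k$ denote the marked string in block $k$. For each $a$, the signs $X_k(a+\tau_k)$, $k\in[K]$, are independent and uniform. As in (A.9), their average is at most $\gamma/4$ for all $a$, except with probability $R/M^2\le1/M$. On this event, the uniform distribution on the marked rows holds every column to at most $\gamma/4$. Hence $\operatorname{val}(A)\le\gamma/4$.

The gap between the two cases is $\gamma/4>2\varepsilon$. An estimator of the value, or a procedure deciding the gap, therefore computes $f_V(b)$ from $X$ with probability at least $\frac23(1-1/M)\ge0.6$. A query to $A$ costs at most two queries to $X$, and a constant number of repetitions raises the success probability to $2/3$.

As a function of $X$, the output $f_V(b)$ is the composition of $f_V$, the search problem on $2B$ bits, and the counting problem on $R$ signs. Applying the composition theorem twice gives

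$$
\mathsf Q(m,n,\varepsilon)=\Omega(K\sqrt B\,R)=\Omega\big(\sqrt{mK}/\gamma\big)=\Omega\big(\sqrt{m\log(1/\varepsilon)}\,\varepsilon^{-2}\big),
$$

where we used $B\ge m/(4K)$ and $R=\Omega(1/\gamma)$. $\square$

### A.8 Proof of Proposition 3

We first analyze one round at a level $h<H$, conditionally on the past. Write $g=\varepsilon_h<2$, and suppose $\sum_i\omega_{t,i}\le Z_t$. Let $I^-\subseteq I^+$ be the two sets bracketing $I_t$. We claim that, except with probability $e^{-10\lambda}$, both of the following hold:

1. $|I^+|\le6k_h$.
2. Every candidate $z$ with $e_i(z)\le0$ for all $i\in I^-$ satisfies
$$
\sum_{i:\,e_i(z)>g/2}\omega_{t,i}\le\frac{Z_t}{12\rho}. \tag{A.10}
$$

The first property follows from Chernoff's bound, since $\mathbb E|I^+|\le2k_h$.

For the second, we use sparse approximation of strategies (Althöfer, 1994; Lipton and Young, 1994). Replace $x$ and $y$ by empirical distributions of $O(\lambda/g^2)$ draws, and round $v$ to a grid of spacing $g/16$. Hoeffding's inequality shows that some such approximation $\widetilde z$ satisfies $|e_i(z)-e_i(\widetilde z)|\le g/8$ for all $i$. There are $\exp\{O(\lambda^2/g^2)\}$ possible approximations.

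If the set $\{i:e_i(\widetilde z)>g/4\}$ has weight at least $Z_t/(12\rho)$, then $I^-$ misses it with probability at most $\exp\{-k_h/(12\rho)\}$. For large $C$, a union bound shows that $I^-$ meets every such set, with the required probability. If $z$ violates (A.10), the set belonging to its approximation is one of these. Some $i\in I^-$ then has $e_i(z)>g/8>0$, which proves the claim.

There are at most $2T^H\le8\rho^2\varepsilon^{-2}$ rounds in total. We may therefore assume that both properties hold in every round entered with $\sum_i\omega_{t,i}\le Z_t$.

We next show, by downward induction on $h$, that the output of $\mathrm{Solve}(h,I)$ has violations at most $0$ on $I$ and at most $\varepsilon_h$ everywhere. At level $H$, this follows from the minimax theorem and $e_i\le2$. At a lower level, the induction hypothesis gives $e_i(z_t)\le0$ on $I\cup I_t$ and $e_i(z_t)\le\rho g$ everywhere. Initially $\sum_i\omega_{1,i}=Z_1$, and (A.10) gives

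$$
\sum_i\omega_{t+1,i}\le e^{1/(2\rho)}Z_t+\frac{e\,Z_t}{12\rho}\le e^{3/(4\rho)}Z_t=Z_{t+1}.
$$

Thus the weight bound holds in every round. The violations are affine, so $\omega_{T+1,i}\le Z_{T+1}$ and $T=4\rho\lambda$ imply

$$
e_i\Big(\frac1T\sum_tz_t\Big)\le\rho g\Big(\frac{\log N}T+\frac3{4\rho}\Big)\le g .
$$

Averaging also preserves the constraints on $I$. This completes the induction.

It remains to count queries. For $t\ge2$, $\log\omega_{t,i}$ is $(t-1)/(\rho g)$ times the violation of a known average of candidates. Estimating that violation to within $g/(16\lambda)$ determines $\log\omega_{t,i}$ to within $1/4$. Amplitude estimation therefore gives a test, costing $\widetilde O(1/g)$ queries, that accepts indices in $I^-$ and rejects indices outside $I^+$. Its error can be made any fixed power of $\varepsilon/N$.

Partition the indices into $\min\{k_h,N\}$ blocks of nearly equal size. In each block, repeatedly use amplitude amplification to find an accepted index not yet listed, stopping at the first unsuccessful search. Except with probability at most $e^{-10\lambda}$, this lists all of $I^-$ and nothing outside $I^+$. There are $O(\min\{k_h,N\})$ searches, so step 2 costs

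$$
\widetilde O\big(\sqrt{Nk_h}/g\big)=\widetilde O\big(\sqrt N\,\varepsilon_h^{-2}\big).
$$

Since the $k_h$ decrease geometrically, $|I\cup I_t|=O(k_0)$. Reading the new entries in step 3 therefore costs $O(k_0k_h)=\widetilde O(\varepsilon^{-2}\varepsilon_h^{-2})$. Level $h$ has $T^{h+1}$ rounds, and

$$
\sum_{h<H}T^{h+1}\varepsilon_h^{-2}=T\varepsilon^{-2}\sum_{h<H}2^{-h}\le2T\varepsilon^{-2}.
$$

The total cost is $\widetilde O(\sqrt N\varepsilon^{-2}+\varepsilon^{-4})$. The failure probabilities sum to less than $1/3$, and aborting when this budget is exceeded makes the query bound hold on every run. $\square$

### A.9 Proofs of Corollaries 1 and 2

When $m+n\ge\varepsilon^{-4}$, the first term in Proposition 3 dominates. Together with Theorem 1, this proves the first assertion of Corollary 1. For the second, take $m=n=\lceil\varepsilon^{-\max\{12,2\alpha'\}}\rceil$ and let $\varepsilon\to0$. The proposed bound would be $o(\sqrt{m+n}\,\varepsilon^{-2})$, contradicting Theorem 1.

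For Corollary 2, put $A'_{ic}=(1+A_{ic})/2\in[0,1]$ and consider

$$
\max\Big\{v:\ v-(A'x)_i\le0\ \text{ for all }i,\quad\sum_cx_c\le1,\quad x\ge0,\quad v\ge0\Big\}.
$$

Its optimal value is $(1+\operatorname{val}(A))/2$. Every feasible point has $\ell_1$ norm at most $2$. An optimal row strategy together with the optimal value forms an optimal dual solution, also of norm at most $2$. Approximating this program to within $\varepsilon/2$ estimates $\operatorname{val}(A)$ to within $\varepsilon$, so Theorem 1 applies. Placing the coefficients on diagonals gives the semidefinite statement. $\square$
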